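# Dispersion on average and the sharp Strichartz estimates in the Friedlander domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivanovici, Lebeau and Planchon proved that waves in the Friedlander domain disperse with a loss of $1/4$, and that this loss is optimal pointwise. We show that, in each layer near the boundary, the loss disappears in $L^r$, $r<4$, after averaging over the time between two reflections. We then determine the exact range of Strichartz estimates with $q>2$ in every dimension, including the borderline cases. For $d\ge5$ it is the full Euclidean range. For $d=3,4$ it is limited by a new counterexample.

## 1. Known and new results

Let $d\ge2$ and $\Omega=\{(x,y):x>0,\ y\in\mathbb R^{d-1}\}$. Let $\Delta=\partial_x^2+(1+x)\Delta_y$ with the Dirichlet condition, and $P=\sqrt{-\Delta}$. The main theorem of [1] states that, for $\psi\in C_c^\infty(0,\infty)$, $0<x_0\le 1$ and small $t>0$,
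$$\|\psi(hP)e^{itP}\delta_{(x_0,0)}\|_{L^\infty}\lesssim h^{-d}\min\{1,(h/t)^{\frac{d-1}2-\frac14}\}.\tag{1}$$
The loss $1/4$ is attained [1], so the exponent in (1) cannot be improved at fixed time. The remaining question is how much of the loss survives in space-time norms. Put
$$\sigma=\frac12-\frac1r,\qquad \beta=d\sigma-\frac1q,\qquad \delta=\frac{d-1}2\sigma-\frac1q,$$
and consider the Strichartz estimate
$$\|e^{itP}f\|_{L^q([0,1];L^r(\Omega))}\le Ch^{-\beta}\|f\|_2\quad\text{for all } 0<h\le1,\ f=\mathbf 1_{[1,2]}(hP)f.\tag{S}$$
The Euclidean admissibility condition is $\delta\ge0$.

**Best previous sufficient conditions.** These have the form $\delta\ge\gamma\sigma$.

- Estimate (1) gives $\gamma=1/4$.
- For $d=2$, Blair, Smith and Sogge [2] obtained $\gamma=1/6$, and Ivanovici, Lebeau and Planchon [3] obtained $\gamma=1/9$.
- For $d\ge3$, Ivanovici, Lascar, Lebeau and Planchon [4] obtained every $\gamma>\frac14-\frac1{4d}$, in general strictly convex domains. The value $\gamma=1/6$ for $d=3$ is sketched in [5]. The range of [4] was recently obtained for the Neumann problem [6].

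**Best previous necessary conditions.** Ivanovici [7, 8] showed that $\delta\ge\frac16(\frac14-\frac1r)$ is necessary, and this loss was conjectured in [1] to be optimal. For $d=2$ the stronger condition $\delta\ge\sigma/10$ was found in [9].

**Theorem 1.** *Let $2<q<\infty$ and $2\le r\le\infty$. Then (S) holds if and only if:*

| dimension | condition |
|---|---|
| $d=2$ | $\frac5q+\frac2r\le1$ |
| $d=3$ | $\frac1q+\frac1r<\frac12$ and $\frac9q+\frac7r\le4$ |
| $d=4$ | $\frac2q+\frac3r\le\frac32$, $\ \frac{36}q+\frac{46}r\le25$ and $(q,r)\ne(\frac83,4)$ |
| $d\ge5$ | $\frac2q+\frac{d-1}r\le\frac{d-1}2$ |

*In this range, if $r<\infty$, then also $\|e^{itP}f\|_{L^q([0,1];L^r)}\lesssim\|(1+P)^\beta f\|_2$ for all $f$.*

For $d=3,4$, the second condition is $\delta\ge\frac29(\frac14-\frac1r)$. The theorem improves the known results in every dimension.

- For $d=2$, $r=\infty$, the threshold drops from $36/7$ to the optimal value $5$, which is attained.
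- For $d=3$, $r=\infty$, the threshold was known to lie between $24/11$ and $12/5$. It equals $9/4$ and is attained.
- For $d\ge4$, we obtain estimates on the Euclidean sharp line $\delta=0$, which the earlier conditions exclude.
- For $d=3,4$, the counterexamples of [7, 8] are not optimal.

We do not treat $q=2$ or general convex domains.

The proof rests on an improved form of (1). The operators $\rho=|D_y|$ and $E=\rho^{-2}P^2-1$ commute with $P$. A ray with $E\sim a\ll1$ rises to height $E$ and is reflected at time intervals $\sim\sqrt a$. Fix a real $\chi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and set
$$U_a(t)=e^{itP}\chi(h\rho)\chi(E/a),\qquad I_j=[j\sqrt a,(j+1)\sqrt a].$$

**Theorem 2.** *There are $a_0>0$ and $j_0$ such that, for $2\le q\le r<4$, $h\le1$, $a\le a_0$ and $j_0\le|j|\le a^{-1/2}$,*
$$\Big\|\int_{I_0}U_a(t)U_a(s)^*F(s)\,ds\Big\|_{L^q(I_j;L^r)}\lesssim\Big[h^{-d}\Big(\frac h{|j|\sqrt a}\Big)^{\frac{d-1}2}\Big]^{1-\frac2r}|I_0|^{\frac2q}\,\|F\|_{L^{q'}(I_0;L^{r'})}.$$

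This is exactly the bound that the Euclidean dispersive estimate would give.

**Sources of the method.** The layers $E\sim a$, the Airy–Poisson formula and the idea of averaging over the worst times come from [3, 4, 5]. Stationary phase on single gallery modes is used in [1, 4]. Dyadic decomposition in the normal momentum appears in [2, 10]. Decomposition by distance to a fold goes back to Phong and Stein [11]. We combine these with space-time $L^2$ bounds, which express that a ray spends little time where the kernel is large.

## 2. Preliminaries

We write $\langle s\rangle=1+|s|$. The exponent $M$ may be taken arbitrarily large.

For $s\gtrsim1$ the Airy function satisfies
$$\mathrm{Ai}(-s)=\sum_\pm e^{\pm\frac23is^{3/2}}\Psi_\pm(s)=\pi^{-\frac12}s^{-\frac14}\Big(\cos\big(\tfrac23s^{3/2}-\tfrac\pi4\big)+O(s^{-3/2})\Big),\tag{2}$$
where $\Psi_\pm$ are symbols of order $-1/4$. It decays superexponentially at $+\infty$, with all its derivatives. Let $-\omega_k$, $k\ge1$, be its zeros.

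We use the Airy phase function $L:\mathbb R\to(0,\infty)$ of [3, Lemma 1]. It is smooth, $L'>0$, and $L(\omega_k)=2\pi k$. For $\omega\gtrsim1$, the difference $L(\omega)-\frac43\omega^{3/2}-\frac\pi2$ is a symbol of order $-3/2$. Poisson summation gives
$$\sum_kF(\omega_k)=\frac1{2\pi}\sum_{N\in\mathbb Z}\int e^{-iNL(\omega)}L'(\omega)F(\omega)\,d\omega,\qquad F\in C_c^\infty.\tag{3}$$

For $\eta\in\mathbb R^{d-1}$ put $\rho=|\eta|$, $E=E_k=\omega_k\rho^{-2/3}$ and $\tau=\tau_k=\rho\sqrt{1+E}$. By [3, Lemma 2], the functions
$$e_k(x,\rho)=\sqrt{2\pi}\,\rho^{1/3}L'(\omega_k)^{-1/2}\mathrm{Ai}\big(-\rho^{2/3}(E-x)\big)$$
form an orthonormal basis of $L^2(\mathbb R_+)$. We identify $f$ isometrically with its coefficients $c=(c_k(\eta))$, so that
$$e^{itP}f=(2\pi)^{-\frac{d-1}2}\sum_k\int e^{i(y\cdot\eta+t\tau)}e_k(x,\rho)c_k(\eta)\,d\eta.\tag{4}$$
For fixed $\rho$,
$$E_{k+1}-E_k\sim\rho^{-1}E_k^{-1/2},\qquad\tau_{k+1}-\tau_k\sim(E_k(1+E_k))^{-1/2}.\tag{5}$$

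We use five standard facts.

**(T1) Large sieve** [12]. If the real numbers $\tau_k$ are $1/T$-separated and $|I|\lesssim T$, then $\int_I|\sum b_ke^{it\tau_k}|^2dt\lesssim T\sum|b_k|^2$.

**(T2) Van der Corput** [13, Ch. VIII]. If $n\ge2$ and $|\phi^{(n)}|\ge\Lambda$ on an interval, then on that interval $|\int e^{i\phi}b|\lesssim\Lambda^{-1/n}(\|b\|_\infty+\|b'\|_1)$.

**(T3) Strichartz estimates without boundary** [14, 15]. Let $\Box=\partial_t^2-\partial_x^2-n(x)\Delta_y$ on $\mathbb R^{1+d}$, where $n\ge c>0$ lies in a bounded subset of $C_b^\infty$. If $\delta=0$, $q>2$, $r<\infty$, $|I|\le1$ and $t_0\in I$, then
$$\|v\|_{L^q(I;L^r)}\lesssim\|v(t_0)\|_{H^\beta}+\|\partial_tv(t_0)\|_{H^{\beta-1}}+\|\Box v\|_{L^1(I;H^{\beta-1})}.$$

**(T4) Square function** [16, 17]. If $\mathcal G\ge0$ is self-adjoint and injective, and $e^{-s\mathcal G}$ is sub-Markovian, then for $1<r<\infty$
$$\|g\|_r\lesssim\Big\|\Big(\int_0^\infty|s\mathcal Ge^{-s\mathcal G}g|^2\frac{ds}s\Big)^{1/2}\Big\|_r.$$

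**(T5) Heat bound.** For $r\le\tilde r$ we have $\|e^{h^2\Delta}\|_{L^r\to L^{\tilde r}}\lesssim h^{-d(1/r-1/\tilde r)}$. This follows from Nash's inequality, since the Dirichlet form of $\Delta$ dominates the Euclidean one. Writing $e^{itP}f=e^{h^2\Delta}e^{itP}e^{-h^2\Delta}f$, we see that (S) at $(q,r)$ implies (S) at $(q,\tilde r)$. We also see that $h$ may be assumed small.

**Reduction.** For sufficiency in Theorem 1, it is enough to prove (S) in three cases:

- **(A)** $d=2$ and $(q,r)=(5,\infty)$.
- **(B)** $d\in\{3,4\}$, $q>2$, $4<r\le\infty$ and $\delta=\frac29(\frac14-\frac1r)$.
- **(C)** $d\ge4$, $\delta=0$ and $2<q\le r<4$.

Every pair in the table follows from these and the trivial pair $(\infty,2)$ by interpolation and (T5). For $d=3$ and $q\ge4$, use pairs (B) approaching $(4,4)$. For $d=4$ and $q=8/3$, use pairs (B) and (C) approaching $(8/3,4)$.

## 3. A bounded number of reflections

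The small dyadic constant $a_0$ will be fixed in Section 4.

**Lemma 3.** *Let $\delta=0$, $2<q<\infty$ and $r<\infty$. Suppose the coefficients of $f$ are supported where $h\tau\sim1$ and either (i) $E\ge a$ with $a=a_0$, or (ii) $E\sim a\le a_0$. If $|I|=\sqrt a$, then $\|e^{itP}f\|_{L^q(I;L^r)}\lesssim h^{-\beta}\|f\|_2$.*

*Proof.* Let $\|f\|_2=1$. In case (i), constants may depend on $a_0$. In case (ii), we have $a^{3/2}\gtrsim h$ because $\omega_k\ge\omega_1$.

Formula (4) extends $u=e^{itP}f$ to $x>-a$ as a solution of the same equation. For $-a\le x\le0$, (2) gives $|e_k|^2\lesssim1/E$ and $|\partial_xe_k|^2\lesssim\rho^2$. By Plancherel, (5) and (T1), for each such $x$,
$$\|u\|^2_{L^2(I\times\mathbb R^{d-1})}\lesssim a^{-1/2},\qquad\|h\partial_xu\|^2_{L^2(I\times\mathbb R^{d-1})}\lesssim a^{1/2}.\tag{6}$$
Put $u_1=e^{itP}(iP)^{-1}f$, $\nabla=(\partial_x,\sqrt{1+x}\,\nabla_y)$, and
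$$\mathcal E=|u|^2+|h\partial_tu|^2+|h\nabla u|^2+|\nabla u_1|^2.$$
Estimate (6) remains true when the coefficients are multiplied by a bounded function. With energy conservation in $x>0$, it gives $|I|^{-1}\int_I\int_{x>-a}\mathcal E\lesssim1$.

Choose cutoffs $\varphi_l(x)$, $l\ge0$, summing to $1$ on $x\ge0$ and supported in $[l-1,l+1]\cap[-a,\infty)$. Their derivatives are uniformly bounded, except that $\varphi_0^{(i)}=O(a^{-i})$ on $[-a,0]$. The function $v=\varphi_lu$ satisfies
$$\partial_tv=\varphi_l\Delta u_1,\qquad(\partial_t^2-\Delta)v=-2\varphi_l'\partial_xu-\varphi_l''u=-2\partial_x(\varphi_l'u)+\varphi_l''u.$$
Since $0<\beta<1$,
$$h^\beta\|g\|_{H^\beta}\le\|g\|_2+h\|g\|_{H^1},\qquad h^\beta\|g\|_{H^{\beta-1}}\le\|g\|_{H^{-1}}+h\|g\|_2.$$
Rescale $y=\sqrt{1+l}\,y'$. On the support of $\varphi_l$, the operator then agrees with one allowed in (T3), uniformly in $l$. The Jacobians contribute the factor $(1+l)^{-(d-1)\sigma/2}\le1$. Applying (T3) and averaging over $t_0$ gives
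$$h^{2\beta}\|\varphi_lu\|^2_{L^q(I;L^r)}\lesssim|I|^{-1}\int_I\int_{x\in\operatorname{supp}\varphi_l}\mathcal E,$$
except for $l=0$ in case (ii).

In that case $\rho\sim1/h$, so each $H^{-1}$ norm is bounded by $Ch$ times the $L^2$ norm. The data terms are bounded as before, since $h/a\lesssim1$. By (6), the part of $h\|(\partial_t^2-\Delta)v\|_{L^1L^2}$ coming from $-a\le x\le0$ is at most
$$Ca^{1/4}a^{1/2}\big(a^{-1}a^{1/4}+ha^{-2}a^{-1/4}\big)\lesssim1.$$
Finally, $|u|^2\lesssim\sum_l|\varphi_lu|^2$ on $\Omega$, and Minkowski's inequality completes the proof. ∎

By Lemma 3(i) and (T5), the part $E>a_0$ of the solution satisfies (S) in cases (A), (B) and (C). The remaining part is
$$\sum_{a\le a_0\text{ dyadic}}U_af_a,\qquad f_a=\mathbf 1_{(a/2,a]}(E)f.\tag{7}$$

## 4. Atoms and their kernels

Fix $h$ and $a$ with $U_a\ne0$. Since $\omega_1>2$, this forces $h^{1/3}\le3\sqrt a$. For $\nu\in\{h^{1/3},2h^{1/3},4h^{1/3},\dots\}$ with $\nu\le3\sqrt a$, put
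$$\lambda=a^{3/2}/h\gtrsim1,\qquad\mu=\nu/\sqrt a\le3,\qquad m=\nu^3/h=\lambda\mu^3\ge1.$$

An *atom of size $\nu$* is an operator
$$Vc(t,x,y)=\sum_k\int e^{i(y\cdot\eta+t\tau)}A(x,E_k,\rho)c_k(\eta)\,d\eta,\qquad(x,y)\in\mathbb R^d,$$
where
$$A=(a\mu)^{-1/2}e^{\frac23i\iota\rho z^{3/2}}B(x,E,\rho),\qquad z=E-x,\quad\iota=\pm1.$$
The amplitude $B$ is supported in the box
$$z/\nu^2\in[1,16],\qquad E/a\in[\tfrac14,4],\qquad h\rho\in[\tfrac14,4].$$
It remains uniformly bounded under repeated application of $\nu^2\partial_x$, $\nu^2\partial_E$ and $\rho\partial_\rho$. All bounds on phases below hold on these boxes. We call the atom *thin* if $B$ is also supported in an $E$-interval of length $2\nu^2$.

**Decomposition of $U_a$.** Insert in (4) a smooth partition of unity in $z$, with one piece supported in $z\le4h^{2/3}$ and the others in $z/\nu^2\in[1,16]$. On $\Omega$ we have $z\le4a$, so only the sizes listed above occur. By (2), each piece of the second kind is a sum of two atoms.

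Cut the first piece into parts supported in $z/h^{2/3}+l\in[1,16]$, $l\ge0$. After a translation in $x$, the $l$-th part is $2^{-l}$ times an atom of size $h^{1/3}$. This holds because $\mathrm{Ai}$ decays rapidly, and because at this size $e^{\pm\frac23i\rho z^{3/2}}$ itself satisfies the bounds required of $B$.

Translations do not affect our norms. So we may treat $U_a$ as a sum of atoms with total weight $O(1)$ at each size $\nu$.

**Lemma 4.** *Every atom satisfies $\|Vc(t)\|_2\lesssim\|c\|$ and $\|Vc\|_{L^2(I_j\times\mathbb R^d)}\lesssim\nu^{1/2}\|c\|$.*

*Proof.* By Plancherel we may fix $\eta$. Write $A_k=A(\cdot,E_k,\rho)$. Then $\|A_k\|_2^2\lesssim\mu$, and the second bound follows from (5) and (T1).

By (5), the phase of $A_k\overline{A_l}$ has derivative of size $\mu|k-l|$ in the variable $x/\nu^2$. Its higher derivatives are $O(\mu|k-l|)$. Hence $|\int A_k\overline{A_l}\,dx|\lesssim\mu\langle\mu(k-l)\rangle^{-2}$, and Schur's test gives the first bound. ∎

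Let $V,V'$ be atoms of sizes $\nu\ge\nu'$, and use primes for the quantities attached to $V'$. The operator $VV'^*$ is a convolution in $(t,y)$, with kernel
$$K(t,x,x',y)=\sum_k\int e^{i(y\cdot\eta+t\tau)}A(x,E_k,\rho)\overline{A'(x',E_k,\rho)}\,d\eta.\tag{8}$$
By (3), $K=\sum_NK_N$, where
$$K_N=\frac{(-i)^N\nu'^2}{h\sqrt{\nu\nu'}}\int e^{iy\cdot\eta}\,\mathcal I_N\,d\eta,\qquad\mathcal I_N=\frac1{\nu'^2}\int e^{i\rho\Phi_N}b\,dE,\tag{9}$$
$$\Phi_N=t\sqrt{1+E}-N\ell+\Theta,\qquad\ell=\frac{L(\rho^{2/3}E)-\pi/2}\rho,\qquad\Theta=\tfrac23\big(\iota z^{3/2}-\iota'z'^{3/2}\big).$$
Here $z'=E-x'$. The amplitude $b$ is independent of $t$ and $N$, is supported in both boxes, and remains bounded under $\nu'^2\partial_E$ and $\rho\partial_\rho$. Moreover
$$\partial_E\ell\sim\sqrt a,\qquad\ell=\tfrac43E^{3/2}+O(a^{3/2}\lambda^{-2}),\tag{10}$$
and the error bound is stable under $E\partial_E$ and $\rho\partial_\rho$.

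Suppose that $|\partial_E\Phi_N|\sim Q$ and $(\nu'^2\partial_E)^i\partial_E\Phi_N=O(Q)$ for all $i$. Then integration by parts gives
$$|\mathcal I_N|\lesssim\langle Q\nu'^2/h\rangle^{-M}.\tag{11}$$
Since $\mathcal I_N$ is radial in $\eta$, the decay of the Fourier transform of the sphere gives
$$|K_N|\lesssim h^{-d}\langle t/h\rangle^{-\frac{d-2}2}\frac{\nu'^2}{\sqrt{\nu\nu'}}\sup_\rho|\mathcal I_N|\qquad\text{for }|y|\gtrsim|t|.\tag{12}$$

For a small constant $c$, call the following the *local situation*:
$$V=V',\qquad|t|\le c\sqrt a,\qquad|x-x'|\le c\nu^2.$$
When $V=V'$, we have $|\partial_E^i\Theta|\sim|x-x'|\nu^{1-2i}$ for each $i\ge0$. So in the local situation (11) gives
$$\begin{aligned}|\mathcal I_N|&\lesssim(|N|\lambda\mu^2)^{-M}&&\text{for }N\ne0,\\|\mathcal I_0|&\lesssim\big\langle(|t|\nu^2+\nu|x-x'|)/h\big\rangle^{-M}&&\text{unless }|x-x'|\sim\nu|t|.\end{aligned}\tag{13}$$

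**Lemma 5.** *Assume either the local situation or $|t|\ge\sqrt a$. If $|y|\le|t|/2$, then $|K|\lesssim h^{-d}\nu'\langle t/h\rangle^{-M}$.*

*Proof.* The trivial bound is $|K_N|\lesssim h^{-d}\nu'\sup|\mathcal I_N|$. Fix $c_1$ small, and then $a_0\ll c_1$.

If $|N|a^{3/2}>c_1|t|$, then (11) applies with $Q=|N|\sqrt a$. The sum of these terms satisfies the bound, because
$$|N|\lambda\mu'^2\ge|N|\lambda^{1/3}\gtrsim|N|^{2/3}\langle t/h\rangle^{1/3}.$$

There are $O(\langle t/h\rangle)$ other terms. If $\sup|\Theta|\le|t|/8$, the radial derivative of $y\cdot\eta+\rho\Phi_N$ has size $|t|$, and we integrate by parts in $\rho$.

Otherwise $|t|\lesssim a^{3/2}$. Then we are in the local situation, $N=0$, and $\nu|x-x'|\gtrsim|t|$. The second line of (13) gives the bound. ∎

**Lemma 6.** *In the local situation,*
$$|K|\lesssim k(t):=h^{-d}\nu\,\langle t/h\rangle^{-\frac{d-2}2}\langle t\nu^2/h\rangle^{-\frac12}\langle t/\nu\rangle^{-1}.$$

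*Proof.* We have $|t|/\nu\le|t|\nu^2/h\lesssim\min(|t|/h,\lambda\mu^2)$. So Lemma 5, (12) and (13) cover everything except the term $N=0$ with $|x-x'|\sim\nu|t|$ and $|y|\ge|t|/2$. There $|t|\lesssim\nu$ and $|\partial_E^2\Phi_0|\sim|t|/\nu^2$. By (T2), $|\mathcal I_0|\lesssim\langle t\nu^2/h\rangle^{-1/2}$. ∎

Define the normalized block norms
$$\Gamma_j(q,r)=h^{2\beta}\max(1,|j|)^{2/q}\,\|VV'^*\|_{L^{q'}(I_0;L^{r'})\to L^q(I_j;L^r)}.$$
By interpolation, $\log\Gamma_j$ is convex in $(1/q,1/r)$. If $V=V'$, factoring through $L^2$ gives
$$\Gamma_j\le|j|^{2/q}\,\Gamma_0\qquad(j\ne0).\tag{14}$$
Convolution with $\langle j\rangle^{-2/q}$ maps $\ell^{q'}$ to $\ell^q$ for $2<q<\infty$. Therefore, with $V'=V$,
$$h^{2\beta}\|V\|^2_{L^2\to L^q([0,1];L^r)}\lesssim\sup_{0\le j\le a^{-1/2}}\Gamma_j(q,r).\tag{15}$$

Let $V=V'$ be thin. Cutting $I_0$ and the $x$-support into $O(1)$ intervals puts us in the local situation. Lemmas 4 and 6 and Young's inequality then give $\Gamma_0\lesssim h^{2\beta}\|k^{2\sigma}\|_{L^{q/2}(-1,1)}$. For small $\epsilon>0$ we have $k\lesssim h^{-d}\nu^{2\epsilon}\langle t/h\rangle^{\epsilon-(d-1)/2}$. Integrating this bound, or $k$ itself, we obtain
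$$\begin{aligned}&\Gamma_0(q,r)\lesssim\nu^{\epsilon}\ \text{ for some }\epsilon>0&&\text{if }\delta>0,\\&\Gamma_0(2,\infty)\lesssim(\nu/h)^{1/2},\quad\Gamma_0(\tfrac92,\infty)\lesssim\nu^{1/9}&&\text{if }d=2,\\&\Gamma_0(2,\infty)\lesssim\log(1/h)&&\text{if }d=3.\end{aligned}\tag{16}$$

## 5. Dispersion after many reflections

**Proposition 7.** *There are constants $C_1$ and $j_0$ with the following property. Let $j_0\le j\le a^{-1/2}$, $R=j\sqrt a/h$ and $2\le q\le r\le\infty$.*

*(a) For any two atoms and $r<4$,*
$$\Gamma_j(q,r)\lesssim R^{-2\delta}(\mu\mu')^{\frac2r-\frac12}.$$

*(b) If $V=V'$ is thin, and either $r<6$ or $j\mu\ge C_1$, then*
$$\Gamma_j(q,r)\lesssim R^{-2\delta}\mu^{\frac4r-1}\min(1,\mu+j\mu^2)^{\frac2q-\frac2r}.$$

*(c) If $V=V'$ is thin and $j\mu\le C_1$, then*
$$\Gamma_j(q,\infty)\lesssim R^{-2\delta}\mu^{\frac2q-1}(mj\mu)^{1/6}.$$

Complex conjugation of (8) reverses $(t,y)$ and preserves the class of atoms, so negative $j$ behave in the same way. By taking adjoints, we may therefore assume $\nu'\le\nu$.

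*Proof.* Only times with $|t-j\sqrt a|\le\sqrt a$ matter. We choose large constants $C_0,C_1,C_2$, and then $j_0$. Put
$$D=h^{-d}R^{-\frac{d-1}2},\qquad\Lambda=\lambda j\mu'^4.$$

**Step 1: interpolation.** Suppose a piece of $K$ has the following operator norms from $I_0$ to $I_j$:

- at most $DQ$ for $(q,r)=(\infty,\infty)$;
- at most $DQ\bar w\sqrt a$ for $(q,r)=(2,\infty)$;
- at most $S\sqrt a$ for $(q,r)=(2,2)$.

Interpolate with weights $1-\frac2q$, $\frac2q-\frac2r$ and $\frac2r$. Since $h^{2\beta}j^{2/q}D^{2\sigma}a^{1/q}=R^{-2\delta}$, the contribution of this piece to $\Gamma_j(q,r)$ is at most
$$R^{-2\delta}\,Q^{2\sigma}S^{2/r}\,\bar w^{\frac2q-\frac2r}.\tag{17}$$
By Hölder's inequality, $\bar w=1$ is always allowed. For $K$ itself, Lemma 4 gives $S\lesssim(\mu\mu')^{1/2}$.

**Step 2: the case $j\mu'^2\ge C_0$.** We claim that
$$|K|\lesssim D(\mu\mu')^{-1/2}.\tag{18}$$
By Lemma 5 we may assume $|y|\ge t/2$. In (8), integration over the sphere produces $e^{\pm i\rho|y|}$ times symbols of order $-(d-2)/2$ in $\rho|y|$.

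For fixed $k$, the radial phase is $\pm\rho|y|+\rho F(E)$, where $F=t\sqrt{1+E}+\Theta$ and $E=\omega_k\rho^{-2/3}$. We compute
$$\rho\,\partial_\rho^2(\rho F)=-\tfrac29EF'+\tfrac49E^2F''.$$
The term $t\sqrt{1+E}$ contributes a negative quantity of size $at\sim ja^{3/2}$. The term $\Theta$ contributes $O(a^{3/2}/\mu')$, which is much smaller because $j\mu'\ge C_0/3$.

The amplitude $B\overline{B'}$ has $\rho$-derivative $O(h\mu'^{-2})$ and is supported in an interval of length $O(\mu'^2/h)$. So its total variation is bounded. By (T2), the $k$-th term of (8) is at most
$$C\,a^{-1}(\mu\mu')^{-1/2}h^{-(d-1)}R^{-\frac{d-2}2}(aR)^{-1/2}.$$
Summing over the $O(\lambda)$ values of $k$ proves (18).

Now (17) gives (a) and (b). Case (c) does not occur here if $j_0$ is large.

**Step 3: localization in time.** From now on assume $j\mu'^2<C_0$. Then $\mu'$ is small, $x'\sim a$ on the support, and $j\lesssim\lambda^{2/3}$. Put
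$$p(x')=4\sqrt{x'(1+x')},\qquad w=\mu+j\mu'^2\lesssim1,\qquad W(t,x')=\sum_N\Big\langle\frac{t-Np(x')}{w\sqrt a}\Big\rangle^{-2}\lesssim1.$$
By (10),
$$2\sqrt{1+E}\,\partial_E\Phi_N=t-Np(x')+O\big(\sqrt a(\mu+|N|\mu'^2)\big).$$
Since $|N|\sqrt a\lesssim|t-Np(x')|+j\sqrt a$, the error is $O(w\sqrt a+\mu'^2|t-Np(x')|)$. The same bound holds for $(\nu'^2\partial_E)^i\partial_E\Phi_N$ when $i\ge1$.

Thus (11) applies with $Q=|t-Np(x')|$ whenever this is at least $C_2w\sqrt a$. Moreover $w\sqrt a\,\nu'^2/h=\lambda\mu'^2w\ge1+\Lambda$. For such $N$ we get
$$|\mathcal I_N|\lesssim(1+\Lambda)^{-2}\Big\langle\frac{t-Np(x')}{w\sqrt a}\Big\rangle^{-2}.\tag{19}$$
In the present notation, (12) reads
$$|K_N|\lesssim D(\mu\mu')^{-1/2}\Lambda^{1/2}\sup_\rho|\mathcal I_N|\qquad(|y|\gtrsim t).\tag{20}$$

Take $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$\phi_N=\phi\Big(\frac{t-Np(x')}{C_2w\sqrt a}\Big),\qquad\phi_*=\phi\Big(\frac{8|y|}{j\sqrt a}\Big).$$
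Let $\mathcal N(x')$ be the set of $N$ for which $\phi_N$ is not identically zero on $|t-j\sqrt a|\le\sqrt a$. Such $N$ satisfy $|Np(x')-j\sqrt a|\lesssim\sqrt a$. So there are $O(1)$ of them, and $N\sim j$. Write
$$K=K^{\rm main}+K^{\rm rem},\qquad K^{\rm main}=(1-\phi_*)\sum_{N\in\mathcal N(x')}\phi_NK_N.$$
Lemma 5, (19) and (20) give
$$|K^{\rm rem}|\lesssim D(\mu\mu')^{-1/2}\min(1,\Lambda^{1/2})\,W.\tag{21}$$
For the term $\phi_*K$ we used that $R\gtrsim h^{-2/3}$, while $W$ and $\Lambda$ are bounded below by fixed powers of $h$.

If $V=V'$ is thin, then $p(x')$ varies by $O(\mu^2\sqrt a)$ on the support. Hence $W(t,x')\lesssim W(t,x_0')$ for any fixed $x_0'$ in the support, and
$$\int_{|t-j\sqrt a|\le\sqrt a}\sup_{x'}W\,dt\lesssim w\sqrt a.$$
So in the thin case, any piece bounded by $DQW$ satisfies (17) with $\bar w\lesssim w$.

**Step 4: distance to the caustic.** Let $N\in\mathcal N(x')$. Since $N\lesssim\lambda$, (10) allows us to replace $\ell$ by $\frac43E^{3/2}$ in $\Phi_N$ and absorb the difference into $b$. In the variable $v=\sqrt{1+E}$, the second derivative of the resulting phase is
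$$g_N(E,x,x')=2\big(\iota G(z)-\iota'G(z')-2NG(E)\big),\qquad G(s)=s^{1/2}+(1+E)s^{-1/2}.$$
It does not depend on $t$.

The last term has size $j/\sqrt a$, and the others are $O(1/\nu')$. Put $g_*=c_2j/\sqrt a$ with $c_2$ small. If $j\mu'\ge C_1$, then $|g_N|\ge g_*$ everywhere. Define
$$S_N^1=\{|g_N|\ge g_*\},\qquad S_N^\kappa=\{\kappa g_*\le|g_N|<2\kappa g_*\}\quad(\kappa=\tfrac12,\tfrac14,\dots).$$
We have
$$|\partial_xg_N|\sim\nu^{-3},\qquad|\partial_{x'}g_N|\sim\nu'^{-3},\tag{22}$$
so $\{g_N=0\}$ is a null set. Restricting the $E$-integral in (9) to $S_N^\kappa$ defines $K_N^\kappa$, and a corresponding splitting $K^{\rm main}=\sum_\kappa K^\kappa$.

For fixed $x,x'$, the set $S_N^\kappa$ is semialgebraic of bounded complexity, hence a union of $O(1)$ intervals. By (T2), its contribution to $\mathcal I_N$ is $O((\kappa\Lambda)^{-1/2})$. As in (20),
$$|K^\kappa|\lesssim D(\mu\mu'\kappa)^{-1/2}W.\tag{23}$$

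**Step 5: space-time $L^2$ bounds.** We claim that for $K^\kappa$ one may take
$$S\lesssim(\mu\mu'\kappa)^{1/2},\qquad\text{and}\qquad S\lesssim\mu\kappa\ \text{ if }\nu=\nu'.\tag{24}$$
By Fourier inversion, $\phi_N$ and $\phi_*$ are superpositions, with bounded total weight, of modulations in $(t,y)$ times unimodular functions of $(N,x')$. Modulating a convolution kernel does not change its $L^2$ operator norm. It therefore suffices to treat
$$\sum_N\xi_N(x')K_N^\kappa,\qquad|\xi_N(x')|\le\mathbf 1_{N\in\mathcal N(x')}.$$

Take the Fourier transform in $(t,y)$. This fixes $\tau$ and $\eta$, and hence $E$. Since $dE\sim h\,d\tau$, (9) shows that the resulting kernel in $(x,x')$ is bounded by
$$C(\nu\nu')^{-1/2}\sum_N\mathbf 1_{N\in\mathcal N(x')}\mathbf 1_{S_N^\kappa}.$$
It is supported where $z\sim\nu^2$ and $z'\sim\nu'^2$. Since $j\mu'^2\lesssim1$, only $O(1)$ values of $N$ occur for a given $E$.

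Schur's test now gives (24) for $\kappa=1$. Pieces with $\kappa<1$ occur only if $j\mu'<C_1$. By (22), for fixed $x$ the variable $x'$ then lies in a set of measure
$$O(\kappa g_*\nu'^3)=O(\kappa j\mu'\nu'^2)=O(\kappa\nu'^2).$$
If $\nu=\nu'$, the same holds with $x$ and $x'$ exchanged. Schur's test proves (24).

Summing over $\kappa$ and subtracting from $K$, we also get $S\lesssim(\mu\mu')^{1/2}$ for $K^{\rm rem}$. By (21), $K^{\rm rem}$ thus satisfies the same bounds as $K^1$.

**Step 6: conclusion.** Insert (23) and (24) in (17). In general the result is $R^{-2\delta}(\mu\mu'\kappa)^{2/r-1/2}$. This is summable in $\kappa$ for $r<4$, which proves (a).

In the thin case the result is
$$R^{-2\delta}\mu^{\frac4r-1}w^{\frac2q-\frac2r}\kappa^{\frac3r-\frac12}.$$
This is summable for $r<6$, and only $\kappa=1$ occurs if $j\mu\ge C_1$. This proves (b).

For (c), note that $w\sim\mu$ and $\Lambda=mj\mu$. Use the variable $z/\nu^2$ in $\mathcal I_N$.

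- The second derivative of $\rho(t\sqrt{1+E}-\frac43NE^{3/2})$ has size $\Lambda$, and its third derivative is $O(\mu^2\Lambda)$.
- The second and third derivatives of $\rho\Theta$ both have size $\nu|x-x'|/h$.

Since $\mu$ is small, either the second or the third derivative of the full phase is $\gtrsim\Lambda$ in absolute value throughout. By (T2) and the trivial bound, $|\mathcal I_N|\lesssim\Lambda^{-1/3}$. With (20) and (21), this gives $|K|\lesssim D\mu^{-1}\Lambda^{1/6}W$. Now (17) proves (c). ∎

**Proof of Theorem 2.** Expand both factors of $U_aU_a^*$ into atoms and sum Proposition 7(a) over $\nu,\nu'$. The sum converges because $2/r-1/2>0$. ∎

## 6. Proof of sufficiency in Theorem 1

### Case (C)

Use Theorem 2 for $|j|\ge j_0$, and Lemma 3(ii) for $|j|<j_0$. Summing the blocks as in (15) gives $\|U_a\|_{L^2\to L^q([0,1];L^r)}\lesssim h^{-\beta}$, uniformly in $a$.

Let $u$ be the sum (7), and let $\mathcal G=-\partial_x^2-x\Delta_y$ with the Dirichlet condition. Its quadratic form is a Dirichlet form, so its semigroup is sub-Markovian. It multiplies coefficients by $\rho^2E$, which has size $a/h^2$ on the support of $f_a$. By (T4), Minkowski's inequality and Schur's test,
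$$\|u\|^2_{L^qL^r}\lesssim h^{-2\beta}\int_0^\infty\Big(\sum_a\min\Big(\frac{sa}{h^2},\frac{h^2}{sa}\Big)\|f_a\|_2\Big)^2\frac{ds}s\lesssim h^{-2\beta}\|f\|_2^2.$$

The same argument with $\mathcal G=-\Delta$, summing over dyadic $h$, derives the last assertion of Theorem 1 from (S). Frequencies below $1$ are handled by (T5).

### Reduction for cases (A) and (B)

A partition of unity in $E$ at scale $\nu^2$ writes an atom as a sum of thin atoms $V_l$. Their supports have bounded overlap in both $E$ and $x$. Hence $|Vc|^2\lesssim\sum_l|V_lc|^2$, and Minkowski's inequality gives $\|V\|\lesssim\sup_l\|V_l\|$ as operators from $L^2$ to $L^qL^r$.

By (7) and (15), it is enough to bound $\Gamma_j$ for thin $V=V'$, uniformly in $0\le j\le a^{-1/2}$, by quantities whose square roots have a bounded sum over $(a,\nu)$. For any $\epsilon>0$, the following three bounds are acceptable:
$$\nu^\epsilon,\qquad h^\epsilon,\qquad m^{-\epsilon}\min(\theta,\theta^{-1})^\epsilon\quad\text{with }\theta=\mu/\sqrt a\text{ or }\theta=\mu^2/\sqrt a.$$
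For the first, use $\nu\le3\sqrt a$. For the second, there are only $O(\log^2(1/h))$ pairs $(a,\nu)$. For the third, sum in $a$ with $\nu$ fixed, and then in $\nu$.

For $j<j_0$, (14) and (16) give the first bound. From now on let $j\ge j_0$.

### Case (A)

Put $\theta=\mu/\sqrt a$ and $J=j\mu\le\theta$. Then
$$j^2\nu=J^2/\theta,\qquad R^{-1/2}\mu^{-1}=\nu(mJ)^{-1/2}.$$

If $J\le C_1$, Proposition 7(c) gives $\Gamma_j(\infty,\infty)\lesssim\nu(mJ)^{-1/3}$. Interpolating with the bound at $(\frac92,\infty)$ from (14) and (16),
$$\Gamma_j(5,\infty)\lesssim\big(j^{4/9}\nu^{1/9}\big)^{9/10}\big(\nu(mJ)^{-1/3}\big)^{1/10}=m^{-1/30}\theta^{-1/5}J^{11/30}.$$
This is acceptable because $J\lesssim\min(1,\theta)$.

If $J\ge C_1$, Proposition 7(b) gives $\Gamma_j(\infty,\infty)\lesssim\nu(mJ)^{-1/2}$. Interpolating with the bound at $(2,\infty)$,
$$\Gamma_j(5,\infty)\lesssim\big(j(\nu/h)^{1/2}\big)^{2/5}\big(\nu(mJ)^{-1/2}\big)^{3/5}=m^{-1/10}\theta^{-1/5}J^{1/10}\le(m\theta)^{-1/10}.$$
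This is acceptable because $\theta\ge C_1$.

### Case (B)

Put $\alpha=1-4/r>0$. Then $2\delta=\alpha/9$ and $\frac2q-\frac2r\ge\frac89\alpha$.

**Suppose $j\mu\ge C_1$.** Put $\theta=\mu^2/\sqrt a$ and $J=j\mu^2\le\theta$. Then $R\mu^9=mJ\theta^2$, and Proposition 7(b) gives the acceptable bound
$$\Gamma_j\lesssim(mJ\theta^2)^{-\alpha/9}\min(1,J)^{8\alpha/9}\le(m\theta^2)^{-\alpha/9}\min(1,\theta)^{7\alpha/9}.$$

**Suppose $j\mu\le C_1$.** We show that $\Gamma_j\lesssim h^\epsilon$. For arbitrary exponents $2\le q\le r$, Proposition 7 gives
$$\Gamma_j(q,r)\lesssim R^{-2\delta}\mu^{\frac2q-2\sigma}\quad(r<6),\qquad\Gamma_j(q,\infty)\lesssim R^{-2\delta}\mu^{\frac2q-1}m^{1/6}.\tag{25}$$

*Let $d=4$.* In case (B) we have $1/q>\sigma$ and $r<46/7<7$. Use (25) directly if $r\le5$, and interpolate between $(q,5)$ and $(q,\infty)$ otherwise. This gives
$$\Gamma_j\lesssim R^{-\frac19(1-\frac4r)}\,m^{\frac16(1-\frac5r)_+}.$$
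For $4<r<7$ we have $\frac16(1-\frac5r)_+<\frac19(1-\frac4r)$. Since $m\lesssim R$ and $R\gtrsim h^{-2/3}$, it follows that $\Gamma_j\lesssim h^\epsilon$.

*Let $d=3$.* The pairs (B) lie on the interpolation segment from $(4,4)$, which is excluded, to $(\frac94,\infty)$. By (25), $\Gamma_j(4,4)\lesssim1$. So it suffices to treat the other end. By (14), (16) and (25),
$$\Gamma_j(\tfrac94,\infty)^2\le\Gamma_j(2,\infty)\,\Gamma_j(\tfrac{18}7,\infty)\lesssim j\,m^{1/6}(R\mu)^{-2/9}\log(1/h).$$
Now $\nu=\mu\sqrt a\lesssim j^{-2}$, so $R\mu=jm/\nu^2\gtrsim mj^5$. Hence $jm^{1/6}\lesssim(R\mu)^{1/5}$, and the right side is $O((R\mu)^{-1/45}\log(1/h))$. Since $R\mu\ge\nu/h\ge h^{-2/3}$, this is $O(h^\epsilon)$.

This completes the proof of sufficiency. ∎

## 7. Proof of necessity in Theorem 1

We use two examples. The first is new. It exploits the fact that $\tau$ is concave in $k$ but convex in the directions orthogonal to $\eta$. For $d\ge3$ there is therefore a direction in which the two effects cancel. Such null directions are familiar from the nonelliptic Schrödinger equation [18]. The second example is a variant of the wave packet in [9].

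### A common lower bound

Let $a=h^{4/9}$ or $a=h^{1/3}$, with $h\to0$. Let $\epsilon$ be small. Until $\epsilon$ is fixed, constants do not depend on it. Put
$$v_0=\sqrt{1+a},\qquad v=\sqrt{1+E}-v_0,\qquad F(v)=\tfrac43E^{3/2},$$
$$p=F'(0)=4v_0\sqrt a,\qquad F_2=F''(0)\sim a^{-1/2},\qquad H=pv_0-F(0)\sim\sqrt a.$$
Both $F_2$ and $H$ are positive.

Suppose we are given sets $\Sigma(v)\subset S^{d-2}$, all of measure comparable to a number $\Sigma$. Let $f$ have coefficients $\mathbf 1_{\mathcal B}$, where
$$\mathcal B=\big\{(k,\rho\vartheta):\ 1.2\le h(\omega_k/a)^{3/2}\le1.8,\ \ |v|\le\epsilon h^{2/3},\ \ \vartheta\in\Sigma(v)\big\},$$
and put $u=e^{itP}f$. Then $h\tau\in[1,2]$ on $\mathcal B$. There are $\sim\lambda$ values of $k$, and for each of them $\rho$ fills an interval of length $\sim\epsilon h^{-1/3}/a$. Thus
$$\|f\|_2^2=|\mathcal B|\sim\epsilon\,a^{1/2}h^{-1/3}h^{1-d}\Sigma.$$

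The identity $L(\omega_k)=2\pi k$ gives $\rho F(v)\equiv-\pi/2+O(1/\lambda)$ modulo $2\pi$. Let $t=Np+s$, with $N$ an integer in $[0,1/p]$. Subtracting $N\rho F(v)$ from $t\tau$ and expanding $F$, we find on $\mathcal B$ that
$$t\tau\equiv\rho\big(NH+sv_0+sv-\tfrac12NF_2v^2\big)-N\pi/2+O(h/a^2)\pmod{2\pi}.\tag{26}$$
Here we used $F'''=O(a^{-3/2})$. For both choices of $a$, $h/a^2\to0$.

In this section write $x=a-z$, with $\epsilon^{-4}h^{2/3}\le z\le a/2$. By (2),
$$e_k(x,\rho)=n_k\big(\cos(\psi-\tfrac\pi4)+O(\epsilon)\big),\qquad0<n_k\sim(az)^{-1/4},$$
where
$$\psi=\tfrac23\rho(E-x)^{3/2}=\rho\big(\tfrac23z^{3/2}+2v_0z^{1/2}v\big)+O(\epsilon).\tag{27}$$
For fixed $k$ we have $\partial_\rho\psi=-\frac23x(E-x)^{1/2}$, which has size $az^{1/2}$. So $\psi$ varies by $\gtrsim1/\epsilon$ over the $\rho$-interval. It follows that the mean of $\cos^2(\psi-\frac\pi4)$ over $\mathcal B$ is $\gtrsim1$.

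Suppose two points $(t_\pm,y_\pm)$ satisfy
$$y_\pm\cdot\eta+t_\pm\tau\equiv\pm\psi+\text{const}_\pm+O(\epsilon)\pmod{2\pi}\quad\text{on }\mathcal B.\tag{28}$$
Then a combination of the two values $u(t_\pm,x,y_\pm)$ with unimodular coefficients equals
$$(2\pi)^{-\frac{d-1}2}\int_{\mathcal B}n_k\big(2\cos^2(\psi-\tfrac\pi4)+O(\epsilon)\big).$$
Fix $\epsilon$ so small that this has modulus $\gtrsim(az)^{-1/4}|\mathcal B|$. If (28) persists when $y_\pm$ are translated by any vector in a box of volume $Y$, then
$$\sum_\pm\|u(t_\pm,x,\cdot)\|_{L^r_y}\gtrsim z^{-1/4}h^{-1/6}(h^{1-d}\Sigma)^{1/2}\,Y^{1/r}\,\|f\|_2.\tag{29}$$

### Example 1: $d\ge3$ and $a=h^{4/9}$

Write $\vartheta=(\vartheta_1,\vartheta_2,\vartheta')$ with $\vartheta'\in\mathbb R^{d-3}$. Put $\Xi=(F_2/H)^{1/2}\sim a^{-1/2}$ and
$$\Sigma(v)=\{\vartheta_1>0,\ \ |\vartheta_2-\Xi v|\le\epsilon h^{5/9},\ \ |\vartheta'|\le\epsilon h^{1/2}\}.$$
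Then $|\vartheta_2|\lesssim\epsilon h^{4/9}$. Since $NH\lesssim1$, we have the cancellation
$$NH\vartheta_2^2-NF_2v^2=NH(\vartheta_2-\Xi v)(\vartheta_2+\Xi v)=O(\epsilon h).\tag{30}$$

Given any $t\in[0,1]$, write $t=Np+s$ with $0\le s<p$. Take $t_\pm=t$ and
$$y_\pm=\Big(-NH-sv_0\pm\tfrac23z^{3/2},\ \ \frac{-s\pm2v_0z^{1/2}}\Xi,\ \ 0\Big).$$
The second coordinate is $O(a)$. Each of $a|\vartheta_2-\Xi v|$, $\sqrt a\,\vartheta_2^2$, $\vartheta_2^4$ and $|\vartheta'|^2$ is $O(\epsilon h)$. Therefore
$$y_\pm\cdot\vartheta=-NH-sv_0-sv+\tfrac12NH\vartheta_2^2\pm\big(\tfrac23z^{3/2}+2v_0z^{1/2}v\big)+O(\epsilon h).$$
Together with (26), (27) and (30), this proves (28).

We may translate $y_\pm$ by up to $\epsilon h$ in the first coordinate, $h^{5/9}$ in the second, and $h^{1/2}$ in the others. Thus
$$Y\sim h^{d/2+1/18},\qquad h^{1-d}\Sigma\sim h^{-d/2+1/18}.$$
Take the $L^r$ norm of (29) over $z\sim\epsilon^{-4}h^{2/3}$. For every $t\in[0,1]$ we obtain
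$$\|u(t)\|_r\gtrsim h^{-\frac{d+1}2\sigma-\frac29(\frac14-\frac1r)}\|f\|_2.$$
For $r=4$, integrating over the whole range of $z$ gives an extra factor $\log^{1/4}(1/h)$. Since $\beta=\frac{d+1}2\sigma+\delta$, (S) requires, for $d\ge3$,
$$\delta\ge\tfrac29\big(\tfrac14-\tfrac1r\big),\qquad\text{and }\ \delta>0\ \text{ if }r=4.\tag{31}$$

### Example 2: $d\ge2$ and $a=h^{1/3}$

Let $\Sigma(v)$ be the cap of radius $\epsilon h^{1/2}$ about $(1,0,\dots,0)$. For $d=2$ this is a single point. Now $NF_2v^2=O(\epsilon h)$.

For $1\le N\le1/p-1$ and $4\epsilon^{-2}h^{1/3}\le s\le\sqrt a$, take
$$t_\pm=Np\pm s,\qquad y_\pm=\big(-NH\mp sv_0\pm\tfrac23z^{3/2},\ 0,\dots,0\big).$$
By (26) and (27), condition (28) holds whenever $|2v_0z^{1/2}-s|\le h^{1/3}$. These $z$ have size $s^2$ and fill an interval of length $\sim sh^{1/3}$. Here $Y\sim h^{d/2}$ and $h^{1-d}\Sigma\sim h^{-d/2}$, so (29) gives
$$\|u(Np+s)\|_r+\|u(Np-s)\|_r\gtrsim\big(s\,h^{\frac13+\frac d2}\big)^{-\sigma}\|f\|_2.$$

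Raise this to the power $q$, integrate in $s$, and sum over the $\sim h^{-1/6}$ values of $N$. After rescaling $s$ by $\sqrt a=h^{1/6}$, we see that (S) requires
$$\int_{Ch^{1/6}}^1s^{-q\sigma}\,ds\lesssim h^{-q\delta}.$$
Hence
$$\delta\ge0,\qquad\delta\ge\tfrac16\big(\sigma-\tfrac1q\big),\qquad\text{and }\ \delta>0\ \text{ if }q\sigma=1.\tag{32}$$

For $d=2$, the second condition in (32) is $\frac5q+\frac2r\le1$, as in [9]. For $d=3$, the first and third give $\frac1q+\frac1r<\frac12$. The remaining conditions in the table are $\delta\ge0$ and (31). This completes the proof of Theorem 1. ∎
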